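\documentclass[twoside]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}

\title{A general bound for curvature integrals of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Weyl's {\em intrinsic volumes} of a closed Riemannian manifold are curvature integrals which include the volume, the total scalar curvature and the Euler characteristic. By theorems of Bishop, Petrunin and Gromov, these three are bounded in terms of the dimension, the diameter and a lower bound for the sectional curvature. A conjecture published by Alesker predicts the same for all intrinsic volumes.

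We prove this conjecture for {\em K\"ahler manifolds}, in every dimension and without a lower bound for the volume. In fact, a lower bound for the holomorphic {\em bisectional} curvature and an upper bound for the diameter control the integral of the {\em absolute value} of every top degree product of Chern forms and the K\"ahler form. In particular, only finitely many complex cobordism classes occur, although the corresponding Riemannian statement is false. The main point is that either the first Chern class is dominated by a fixed multiple of the K\"ahler class, or the manifold is a smooth family of Fano manifolds, to whose base the problem descends.
\end{abstract}

\subsection*{Acknowledgements.}
The problem studied here is the boundedness conjecture of S.~Alesker \cite{Al}. The closest earlier results known to the author are A.~Petrunin's bound for the total scalar curvature \cite{Pe} and the Chern class inequalities of Demailly, Peternell and Schneider \cite{DPS} for manifolds with nef tangent bundle. Our proof adapts the smoothness theorem for contractions of such manifolds \cite{DPS,SW}, the comparison argument in G.~Liu's three circle theorem \cite{Liu}, and a standard use of positivity of direct images.

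The method is complex analytic, and it does {\em not} settle the conjecture for general Riemannian manifolds. For non-projective manifolds we use W.~Ou's characterization of uniruled K\"ahler manifolds, which we quote from the preprint \cite{Ou}. For projective manifolds, with arbitrary K\"ahler metrics, \cite{BDPP} is enough.

\section{Curvature integrals and Lelong numbers}

We begin with the problem and some notation. Manifolds are compact and connected, except for parameter spaces and for open subsets used in local arguments.

A Riemannian manifold $M$ of dimension $N$ has intrinsic volumes $V_0(M),\dots,V_N(M)$. They vanish for $N-j$ odd, and $V_{N-2k}(M)$ is the integral of the $k$-th {\em Lipschitz--Killing curvature}, a polynomial of degree $k$ in the curvature tensor \cite{Al,Gray}. The conjecture asks for a bound
\begin{equation}\label{eq:conj}
|V_j(M)|\le C(N,\kappa,D)\qquad\text{if}\quad \sec\ge-\kappa,\quad \diam M\le D .
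\end{equation}

\begin{ex}
The following cases are known.
\begin{enumerate}
\item $V_N$ is the volume, so Bishop's inequality applies.
\item $V_0$ is the Euler characteristic, which is bounded by Gromov's Betti number theorem \cite{Gro}.
\item $V_{N-2}$ is proportional to the total scalar curvature, which is bounded by \cite{Pe}. For a related bound on non-collapsed polarized K\"ahler manifolds compare \cite{LS}.
\end{enumerate}
\end{ex}

Let now $(M,g,J)$ be K\"ahler of complex dimension $m$, with K\"ahler form $\omega=g(J\cdot,\cdot)$ and class $w=[\omega]$. Write $\Theta=\frac{i}{2\pi}\nabla^2$ for the curvature of the holomorphic tangent bundle, so that $\det(1+\Theta)=\sum c_k(\Theta)$ is the total Chern form. The $k$-th Lipschitz--Killing density of $M$ is
\begin{equation}\label{eq:LK}
c_k(\Theta)\wedge\omega^{m-k}/(m-k)!
\end{equation}
(see \cite[Chapter 7]{Gray}). The {\em bisectional curvature} of two unit vectors is
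\[ B(e,e')=R(e,Je,Je',e')=R(e,e',e',e)+R(e,Je',Je',e). \]
Thus $\sec\ge-\kappa$ implies $B\ge-2\kappa$.

If $B\ge-\kappa$ with $\kappa>0$, we can multiply $g$ by $\kappa/2\pi$ to obtain $B\ge-2\pi$. This does not change $\Theta$. The normalized condition says that
\begin{equation}\label{eq:G}
\Theta':=\Theta+\omega\otimes\mathrm{id}\ \ge 0
\end{equation}
in the sense of Griffiths: the $(1,1)$-form $\langle\Theta'v,v\rangle$ is semipositive for each tangent vector $v$. Under this condition,
\[ \alpha:=c_1(\Theta)+(m+1)\omega=\operatorname{tr}\Theta'+\omega \]
is a K\"ahler form with $\alpha\ge\omega$.

\begin{lem}\label{lem:point}
Assume (\ref{eq:G}), and let $P$ be an invariant polynomial on $m\times m$ matrices, homogeneous of degree $k\le m$. Then, pointwise,
\[ |P(\Theta)\wedge\omega^{m-k}|\le C(m,P)\,\alpha^m . \]
\end{lem}

\begin{proof}
Completing a unit vector $v$ to a unitary basis gives $0\le\langle\Theta'v,v\rangle\le\operatorname{tr}\Theta'\le\alpha$. By polarization, each entry of $\Theta$ in a unitary basis is a linear combination, with universal coefficients, of $(1,1)$-forms $\gamma$ satisfying $0\le\gamma\le\alpha$. The product of $m$ such forms lies between $0$ and $\alpha^m$.
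\end{proof}

So we have to bound the single intersection number $(c_1(M)+(m+1)w)^m$. We do this with Lelong numbers.

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For a closed real $(1,1)$-form $\theta$, a quasi-plurisubharmonic function $\varphi\not\equiv-\infty$ is {\em $\theta$-psh} if $\theta+dd^c\varphi\ge0$. The class $a=[\theta]$ is {\em pseudoeffective} if such a function exists. We write $a\preceq b$ if $b-a$ is pseudoeffective. The Lelong number $\nu(\varphi,x)$ is the largest $\nu$ such that $\varphi\le\nu\log|z|^2+O(1)$ in coordinates centered at $x$. For a pseudoeffective class $a=[\theta]$ on a K\"ahler manifold $X$ of dimension $n$, set
\[ \tau(a):=\sup\{\nu(\varphi,x)\ :\ \varphi\text{ is $\theta$-psh},\ x\in X\}. \]
We use the following properties.

\begin{itemize}
\item {\bf (L1)} $\tau(ta)=t\,\tau(a)$ for $t>0$, and $0\preceq a\preceq b$ implies $\tau(a)\le\tau(b)$. This is clear from the definition.
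\item {\bf (L2)} If $a$ is K\"ahler, then $a^n\le\tau(a)^n$. Indeed, by Demailly's mass concentration, for $\nu^n<a^n$ there is a $\theta$-psh function with Lelong number at least $\nu$ at a given point (\cite[\S 6]{De2}, and compare \cite{TW}).
\item {\bf (L3)} If $\theta$ is K\"ahler, then $\tau(a)$ is already the supremum over $\theta$-psh functions with {\em analytic singularities}, that is, locally of the form $\lambda\log\sum|f_j|^2+O(1)$ with $f_j$ holomorphic \cite[Prop.~3.7]{De1}. Moreover, each $\theta$-psh function is a decreasing limit of smooth $\theta$-psh functions \cite{BK}.
\item {\bf (L4)} If $\nu(\varphi,x)<1$, then $e^{-\varphi}$ is integrable near $x$ \cite{Sk}.
\item {\bf (L5)} There is a constant $c=c(m)\ge1$ with $\tau(c_1(F))\le c$ for all Fano manifolds $F$ of dimension $1\le f\le m$. Indeed, by boundedness \cite{Ca2,KMM}, $-lK_F$ is very ample for some $l=l(m)$, and $c_1(F)^f$ is bounded. The Lelong numbers of a closed positive current in projective space are at most its degree, which here is $l^{f-1}c_1(F)^f$.
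\end{itemize}

The diameter enters only through the next lemma.

\begin{lem}\label{lem:diam}
Assume (\ref{eq:G}), and put $b=\sqrt{2\pi}$ and $D=\diam M$. Then
\[ 1+\tau(w)\le\cosh(bD). \]
\end{lem}

\begin{proof}
Suppose that $\varphi$ is $\omega$-psh and $\nu(\varphi,x)>\nu>\cosh(bD)-1$. Choose $\mu>2$ so close to $2$ that
\[ h'(r)=\frac{b}{\sinh br}\bigl(2\nu-\mu(\cosh br-1)\bigr) \]
is positive on $(0,D]$. A primitive $h$ satisfies $h(r)=\nu\log r^2+O(1)$ for $r\to0$, and
\[ h''+b\coth(br)\,h'=-\mu b^2 . \]
The function $\varphi-h(d(x,\cdot))$ is upper semicontinuous on $M\setminus\{x\}$ and tends to $-\infty$ at $x$. So it attains its maximum at a point $y\ne x$.

Let $\gamma$ be a minimizing geodesic from $x$ to $y$, of length $r$ and with final unit tangent vector $e$. For small $\epsilon>0$, the function $r_\epsilon=\epsilon+d(\gamma(\epsilon),\cdot)$ is smooth near $y$. It majorizes $d(x,\cdot)$, with equality at $y$. Therefore $\varphi-h(r_\epsilon)$ has a local maximum at $y$, and the submean inequality gives
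\begin{equation}\label{eq:max}
\omega+dd^c h(r_\epsilon)\ge0\quad\text{at } y .
\end{equation}
The field $J\dot\gamma$ is parallel, and the plane spanned by $\dot\gamma$ and $J\dot\gamma$ has curvature $B(\dot\gamma,\dot\gamma)\ge-b^2$. The second variation formula, applied to $\sinh(b(t-\epsilon))J\dot\gamma(t)$, gives
\[ \nabla^2r_\epsilon(Je,Je)\le b\coth(b(r-\epsilon)). \]
For any smooth function $u$ one has $4\pi\,dd^cu(e,Je)=\nabla^2u(e,e)+\nabla^2u(Je,Je)$. Evaluating (\ref{eq:max}) on $(e,Je)$ and letting $\epsilon\to0$, we obtain $0\le4\pi-\mu b^2=2\pi(2-\mu)$. This is a contradiction.
\end{proof}

\begin{rem}
This is the comparison argument of \cite{Liu}, applied to $\omega$-psh functions in place of holomorphic functions.
\end{rem}

It remains to compare $c_1(M)$ with $w$. For a K\"ahler class $w$ on a manifold $X$ of dimension $n$, define
\[ \sigma(X,w):=\inf\Bigl\{\frac{w\cdot C}{c_1(X)\cdot C}\ :\ C\subset X\text{ a rational curve},\ 0<c_1(X)\cdot C\le n+1\Bigr\}, \]
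with $\inf\emptyset=\infty$. We need three known results.

\begin{itemize}
\item {\bf (R1)} There are a modification $\mu:X'\to X$ and a surjective holomorphic map $q:X'\to Z$ of K\"ahler manifolds with the following properties. The manifold $Z$ is not uniruled, the general fiber of $q$ is projective and rationally connected, and $\mu$ is an isomorphism near this fiber. This is the rational quotient of $X$ (\cite{Ca1,Ca2,GHS}, and compare \cite{CH}).
\item {\bf (R2)} The canonical class of a K\"ahler manifold which is not uniruled is pseudoeffective (\cite{BDPP} in the projective case, \cite{Ou} in general).
\item {\bf (R3)} Let $q:X'\to Z$ be a surjective holomorphic map of K\"ahler manifolds with connected fibers, and let $\beta$ be a K\"ahler class on $X'$. If $K_G+\beta|_G$ is K\"ahler on the general fiber $G$, then $K_{X'/Z}+\beta$ is pseudoeffective \cite{Pa,Gu,CH}.
\end{itemize}

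\begin{lem}\label{lem:psef}
The class $w-s\,c_1(X)$ is pseudoeffective for every real number $s$ with $0<s\le\sigma(X,w)$.
\end{lem}

\begin{proof}
Let $G$ be a general fiber in (R1), considered as a submanifold of $X$. Then $K_G=K_X|_G$. Since $H^2(G,\OO_G)=0$, the class $w|_G$ is an ample real divisor class. By Mori's cone theorem, the $K_G$-negative extremal rays are spanned by rational curves with $0<-K_G\cdot C\le\dim G+1$. So $K_G+w/s$ is nef on $G$, by the definition of $\sigma$.

Choose a K\"ahler class $w'$ on $X'$. By (R2) and (R3), the class $K_{X'}+\mu^*w/s+\epsilon w'$ is pseudoeffective for each $\epsilon>0$. Push it down to $X$ and let $\epsilon\to0$.
\end{proof}

If $\sigma(M,w)$ is bounded from below, these lemmas already give the required estimate. But $\sigma$ can be arbitrarily small, as for a product with a small round $\PP^1$. This is the subject of the next section.

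\section{Admissible pairs and Fano fibrations}

We will argue by induction on the dimension. Since a curvature bound need not descend along a holomorphic map, we keep only two of its cohomological consequences. Fix the integer $m\ge1$. Let $\PP(T_X)$ be the bundle of one-dimensional quotients of $T_X$, and let $\xi_X=c_1(\OO(1))$ be its tautological class.

\begin{defi}
\begin{enumerate}
\item A pair $(X,w)$, with $w$ a K\"ahler class on a manifold $X$ of dimension $1\le n\le m$, is {\em admissible} if both classes
\[ \xi_X+w\ \text{ on }\PP(T_X)\qquad\text{and}\qquad c_1(X)+mw\ \text{ on }X \]
contain smooth semipositive forms. In this case
\[ a(X,w):=c_1(X)+(m+1)w \]
is a K\"ahler class.
\item A {\em Fano fibration} is a holomorphic submersion $\pi:X\to Y$ whose fibers are Fano manifolds of positive dimension. We write $c_1(X/Y)=c_1(X)-\pi^*c_1(Y)$.
\end{enumerate}
\end{defi}

\begin{ex}\label{ex:adm}
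If $M$ satisfies (\ref{eq:G}), then $(M,w)$ is admissible and $a(M,w)=[\alpha]$. For the first class use the metric on $\OO(1)$ induced by $g$, and for the second use $\operatorname{tr}\Theta'$.
\end{ex}

Recall that a Fano manifold $F$ is simply connected and satisfies $H^i(F,\OO_F)=0$ for $i>0$.

\begin{lem}\label{lem:fib}
Let $(X,w)$ be admissible of dimension $n$, and assume $\sigma:=\sigma(X,w)<1/(n+1)$. Then $\sigma>0$, and there is a Fano fibration $\pi:X\to Y$ with $w|_F=\sigma\,c_1(F)$ for each fiber $F$.
\end{lem}

\begin{proof}
\begin{enumerate}
\item {\bf Small curves are free.} Let $u:\PP^1\to X$ be non-constant, with area $\int u^*w<1$. Write $u^*T_X=\bigoplus\OO(d_i)$. Each quotient $\OO(d_i)$ defines a lift of $u$ to $\PP(T_X)$, so that $d_i+\int u^*w\ge0$. Since the $d_i$ are integers, they are non-negative. One of them is at least $2$, because $du\ne0$.

\item {\bf A compact family.} Curves of area less than $1$ represent only finitely many real homology classes. So the infimum $\sigma$ is attained and is positive. Among the curves attaining it, choose one of least area, and let $\beta\in H_2(X,\RR)$ be its class. Then $w\cdot\beta<1$.

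Suppose $\beta=\sum[C_i]$ is a sum of at least two classes of rational curves. By step 1, each $c_1(X)\cdot C_i$ is positive, hence at most $n+1$. Therefore $w\cdot C_i\ge\sigma\,c_1(X)\cdot C_i$, and summing shows that equality holds for all $i$. This contradicts the choice of $\beta$.

So every stable map of genus zero and class $\beta$ is a map from $\PP^1$ which is birational onto its image. By Gromov compactness \cite{MS} and step 1, these maps modulo reparametrization form a compact complex manifold $H$, possibly disconnected. Let $p:U\to H$ be the universal $\PP^1$-bundle and $e:U\to X$ the evaluation map. It is a surjective submersion, since the bundles $u^*T_X$ are globally generated.

\item {\bf Chains.} Call two points of $X$ equivalent if they are joined by a chain of curves from $H$. Put
\[ U_k=\{(u_1,u_1',\dots,u_k,u_k')\in U^{2k}:\ p(u_i)=p(u_i'),\ e(u_i')=e(u_{i+1})\}. \]
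Let $e_0=e(u_1)$ and $e_1=e(u_k')$ be the two end point maps. The spaces $U_k$ are compact manifolds. The map $e_0$ and the forgetful maps $U_{k+1}\to U_k$ are surjective submersions.

Fix $x\in X$. Among all $k$ and all connected components $V$ of $e_0^{-1}(x)\subset U_k$, choose one for which the irreducible analytic set $F=e_1(V)$ has the largest dimension $f(x)$. Let $V'\subset U_{k+1}$ be a component lying over $V$. It maps onto $V$. Moving $u_{k+1}'$ to $u_{k+1}$ in its fiber of $p$ shows that $e_1(V')\supset F$, so $e_1(V')=F$. Thus every curve from $H$ meeting $F$ lies in $F$, and $F$ is the equivalence class of $x$.

The number $f(x)$ is the largest rank of $de_1|_{\ker de_0}$ over $x$. Since $e_0$ is open, $f$ is lower semicontinuous.

\item {\bf The classes are Fano manifolds.} We have $e^{-1}(F)=p^{-1}(H_F)$ for a compact analytic set $H_F\subset H$. Since $e$ and $p$ are submersions,
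\[ e^{-1}(\operatorname{Sing}F)=p^{-1}(\operatorname{Sing}H_F). \]
So $\operatorname{Sing}F$ is a union of equivalence classes, and hence is empty.

The K\"ahler manifold $F$ is connected by chains of curves, so it is projective \cite{Ca1}. The manifold $H_F$ maps injectively to a Chow variety of $F$. Therefore $H_F$, $p^{-1}(H_F)$ and $V$ are projective too. In particular $e_1^*:H^2(F,\RR)\to H^2(V,\RR)$ is injective.

Let $N$ be the normal bundle of $F$. Then $e^*N$ is the pull-back under $p$ of the normal bundle of $H_F$. Similarly, $\zeta=w-\sigma c_1(X)$ has degree zero on our curves, so $e^*\zeta$ is a pull-back under $p$. Passing along the chains, we obtain on $V$
\[ e_1^*N\simeq e_0^*N,\qquad e_1^*\zeta=e_0^*\zeta . \]
But $e_0$ is constant on $V$. Hence $e_1^*N$ is trivial, and $c_1(N)=0$ and $\zeta|_F=0$ in real cohomology. So $w|_F=\sigma c_1(F)$, and $F$ is Fano.

\item {\bf The quotient.} Since $e_1^*N$ is trivial, both $N$ and $N^*$ are nef. Such a bundle is a successive extension of unitary flat bundles \cite[Thm.~1.18]{DPS}. As $F$ is Fano, $N$ is trivial and $H^1(F,N)=0$.

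By Kodaira's theorem \cite{Ko}, $F$ belongs to a smooth family of submanifolds $F_z$ with tangent space $H^0(F,N)$. As $N$ is trivial, this family fibers a neighborhood $O$ of $F$ over a ball. The union of those curves from $H$ which are not contained in $O$ is compact and disjoint from $F$. So for small $z$, every curve from $H$ meeting $F_z$ lies in $O$, and hence in $F_z$. By the lower semicontinuity of $f$, the connected manifold $F_z$ is then a single equivalence class.

These balls are charts which make the set $Y$ of equivalence classes a compact complex manifold, and $X\to Y$ a Fano fibration.\qedhere
\end{enumerate}
\end{proof}

\begin{rem}
Steps 3 to 5 follow the method of \cite{DPS,SW} for manifolds with nef tangent bundle, where {\em all} rational curves are free. Here the integrality of the $d_i$ gives freeness for the small curves, and no others occur in the argument.
\end{rem}

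The next lemma transports positivity and Lelong numbers to the base. If $Y$ is a point, we put $\tau=0$ on $Y$.

\begin{lem}\label{lem:down}
Let $\pi:X\to Y$ be a Fano fibration with $X$ K\"ahler and fibers of dimension at most $m$. Let $a$ be a real $(1,1)$-class with $a|_F=c_1(F)$ for each fiber $F$. Then
\[ a=c_1(X/Y)+\pi^*\gamma \]
for a unique class $\gamma$ on $Y$, and the following hold.
\begin{enumerate}
\item If $a$ contains a smooth semipositive form, or a K\"ahler form, then so does $\gamma$.
\item If $a$ is K\"ahler, then $\tau(a)\le c+2c\,\tau(\gamma)$, with $c$ as in (L5).
\end{enumerate}
\end{lem}

\begin{proof}
By (L5) we may assume $\dim Y>0$. Uniqueness holds because the fibers are simply connected.

Choose a smooth hermitian metric on $-K_{X/Y}$, that is, a smooth family of volume forms $\mu_y$ on the fibers $F_y$. Let $\chi$ be its Chern form, and let $\theta\in a$ be a closed real $(1,1)$-form. For a small ball $\Delta\subset Y$, the form $\theta-\chi$ is exact on $\pi^{-1}(\Delta)$, and $H^1(\pi^{-1}(\Delta),\OO)=0$. So $\theta=\chi+dd^cu$ there. Put
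\[ v(y)=-\log\int_{F_y}e^{-u}\mu_y . \]
The function $u$ is unique up to a pluriharmonic function of $y$. Hence $\theta_Y=dd^cv$ and $u-v\circ\pi$ are globally defined, and
\[ \theta=\chi+\pi^*\theta_Y+dd^c(u-v\circ\pi). \]
So we can take $\gamma=[\theta_Y]$.

Berndtsson's theorem \cite[Thm.~1.2]{Be} states that for a proper submersion with K\"ahler total space and a semipositive hermitian line bundle $L$, the $L^2$-metric on $\pi_*(K_{X/Y}+L)$ is Nakano semipositive. Assume $\theta\ge0$, and apply it over $\Delta$ to $L=-K_{X/Y}$ with the metric $e^{-u}\mu$. The direct image is generated by the section $1$, whose squared norm is $e^{-v}$. Thus $\theta_Y\ge0$. If $\theta>0$, the same argument applies locally to $u-\epsilon|y|^2$ and gives $\theta_Y>0$. This proves 1.

Now let $\theta$ be K\"ahler, and let $\varphi$ be $\theta$-psh. Then
\begin{equation}\label{eq:I}
I(\varphi)(y):=-\log\int_{F_y}e^{-\varphi}\,e^{v(y)-u}\mu_y
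\end{equation}
is $\theta_Y$-psh or identically $-\infty$. For smooth $\varphi$ this is what we have just proved. The general case follows from (L3) by monotone convergence. The measures $e^{v(y)-u}\mu_y$ have mass one, so
\begin{equation}\label{eq:sup}
I(\varphi)(y)\le\sup_{F_y}\varphi .
\end{equation}

To prove 2, we may assume by (L3) that $\varphi$ has analytic singularities. Fix $x\in X$. Let $F$ be the fiber through $x$, and let $z$ be coordinates on $Y$ centered at $\pi(x)$. Write $\varphi=\lambda\log\sum|f_j|^2+O(1)$ near $x$, and let $d$ be the least vanishing order of the $f_j$ along $F$. Then $\nu_F=\lambda d$ is the generic Lelong number of $\varphi$ along $F$. Using such a description near each point of $F$, we get
\begin{equation}\label{eq:along}
\varphi\le\nu_F\log|z|^2+O(1)\quad\text{near }F .
\end{equation}

Take a general line through $z=0$, with coordinate $t$. On its preimage, $\varphi-\nu_F\log|t|^2$ is bounded above near $F$, so it extends across $F$ as a $\theta$-psh function. Near $x$ it equals $\lambda\log\sum|f_j/t^d|^2+O(1)$. Its restriction to $F$ is therefore not identically $-\infty$, and has Lelong number at least $\nu(\varphi,x)-\nu_F$ at $x$. Since $[\theta|_F]=c_1(F)$, property (L5) gives
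\[ \nu(\varphi,x)\le c+\nu_F . \]

Finally, $\varphi/2c$ is also $\theta$-psh. By (L5), its restriction to a general fiber has Lelong numbers at most $1/2$. So $I(\varphi/2c)\not\equiv-\infty$ by (L4). By (\ref{eq:sup}) and (\ref{eq:along}), this $\theta_Y$-psh function has Lelong number at least $\nu_F/2c$ at $\pi(x)$. Hence $\nu_F\le2c\,\tau(\gamma)$.
\end{proof}

\begin{rem}
Adding a small multiple of a singular weight, so that it stays integrable on the general fiber, is a familiar device in the study of nef anticanonical bundles (compare \cite{EG}). What matters here is that the multiple $1/2c$ depends only on the dimension.
\end{rem}

We can now state and prove our main result.

\begin{thm}\label{thm:main}
There is a constant $C(m)$ such that every admissible pair satisfies
\begin{equation}\label{eq:tau}
\tau\bigl(a(X,w)\bigr)\le C(m)\bigl(1+\tau(w)\bigr).
\end{equation}
Consequently, let $M$ be a compact connected K\"ahler manifold of complex dimension $m$ with bisectional curvature $B\ge-\kappa$, where $\kappa>0$. Then for every invariant polynomial $P$, homogeneous of degree $k\le m$,
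\begin{equation}\label{eq:main}
\int_M\bigl|P(\Theta)\wedge\omega^{m-k}\bigr|\ \le\ C(m,P)\,\kappa^{k-m}\cosh^m\bigl(\sqrt{\kappa}\,\diam M\bigr).
\end{equation}
\end{thm}

\begin{proof}
Put $s_n=2^{-n}/(m+1)$. We show by induction on $n\le m$ that there is a constant $C_n$, depending only on $n$ and $m$, with the following property.
\begin{itemize}
\item[$(*_n)$] If $(X,w)$ is admissible of dimension $n$, and $0\le u\le s_{n+1}$ is such that $w-u\,c_1(X)$ is pseudoeffective, then
\[ \tau\bigl(a(X,w)\bigr)\le C_n\bigl(1+\tau(w-u\,c_1(X))\bigr). \]
\end{itemize}
The case $u=0$ is (\ref{eq:tau}). We may choose the $C_n$ increasing in $n$. Write $c_1=c_1(X)$ and $\sigma=\sigma(X,w)$.

\begin{enumerate}
\item {\bf The case $\sigma\ge s_n$.} Lemma \ref{lem:psef} gives $c_1\preceq w/s_n$, so that
\begin{equation}\label{eq:large}
a(X,w)\preceq(s_n^{-1}+m+1)\,w .
\end{equation}
Since $u\le s_n/2$, we also have $w\preceq2(w-uc_1)$. Now $(*_n)$ follows from (L1).

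\item {\bf Descent of admissibility.} From now on assume $\sigma<s_n$, and let $\pi:X\to Y$ be the fibration of lemma \ref{lem:fib}. If $Y$ is a point, then $a(X,w)=(1+(m+1)\sigma)c_1$ and $\tau(a(X,w))\le2c$ by (L5). This also completes the case $n=1$.

So let $\dim Y>0$. Applied to $w/\sigma$, lemma \ref{lem:down} gives a K\"ahler class $w_Y$ on $Y$ with
\[ w=\sigma\,c_1(X/Y)+\pi^*w_Y . \]
For all $t\ge0$ it follows that
\begin{equation}\label{eq:t}
c_1+tw=(1+t\sigma)\,c_1(X/Y)+\pi^*\bigl(c_1(Y)+tw_Y\bigr).
\end{equation}
Taking $t=m$ and dividing by $1+m\sigma$, we see from lemma \ref{lem:down} that $c_1(Y)+mw_Y$ contains a semipositive form.

The surjection $T_X\to\pi^*T_Y$ embeds $X'=X\times_Y\PP(T_Y)$ in $\PP(T_X)$. The projection $\pi':X'\to\PP(T_Y)$ is a Fano fibration, and
\[ (\xi_X+w)|_{X'}=\sigma\,c_1\bigl(X'/\PP(T_Y)\bigr)+\pi'^*(\xi_Y+w_Y). \]
By the same lemma, $\xi_Y+w_Y$ contains a semipositive form. Thus $(Y,w_Y)$ is admissible.

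Now take $t=m+1$ in (\ref{eq:t}). Since $1+t\sigma\le2$, part 2 of lemma \ref{lem:down} yields
\begin{equation}\label{eq:step}
\tau\bigl(a(X,w)\bigr)\le2c\bigl(1+\tau(a(Y,w_Y))\bigr).
\end{equation}

\item {\bf The induction step.} Put $\eta=w_Y-\sigma c_1(Y)$, so that
\begin{equation}\label{eq:eta}
\pi^*\eta=w-\sigma c_1 .
\end{equation}
This class is pseudoeffective by lemma \ref{lem:psef}. For a form $\theta\in\eta$, each $\pi^*\theta$-psh function is constant on the fibers, and so is the pull-back of a $\theta$-psh function. Hence $\eta$ is pseudoeffective and $\tau(\eta)=\tau(w-\sigma c_1)$.

The restriction of $w-uc_1$ to a general fiber $F$ is pseudoeffective and equals $(\sigma-u)c_1(F)$. Therefore $u\le\sigma$, and
\[ w-uc_1=\Bigl(1-\frac u\sigma\Bigr)w+\frac u\sigma(w-\sigma c_1)\succeq\frac{\sigma-u}{\sigma}\,w . \]
Together with $-c_1\preceq mw$, this gives
\[ w-\sigma c_1\preceq(w-uc_1)+m(\sigma-u)w\preceq(1+m\sigma)(w-uc_1). \]
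So $\tau(\eta)\le2\tau(w-uc_1)$.

As $\sigma<s_n\le s_{\dim Y+1}$, the induction hypothesis applies to $(Y,w_Y)$ with $\sigma$ in place of $u$. It gives
\[ \tau\bigl(a(Y,w_Y)\bigr)\le C_{n-1}\bigl(1+2\tau(w-uc_1)\bigr). \]
With (\ref{eq:step}), this proves $(*_n)$.
\end{enumerate}

For the last statement, rescale the metric so that $\kappa=2\pi$. Then $(M,w)$ is admissible by example \ref{ex:adm}. By (L2), (\ref{eq:tau}) and lemma \ref{lem:diam},
\[ \int_M\alpha^m\le\tau\bigl(a(M,w)\bigr)^m\le C(m)^m\cosh^m\bigl(\sqrt{2\pi}\,\diam M\bigr). \]
Lemma \ref{lem:point} now gives (\ref{eq:main}).
\end{proof}

\section{Examples}

In the following examples $M$ is a compact connected K\"ahler manifold of complex dimension $m$, with $B\ge-\kappa$ and $\diam M\le D$.

\begin{ex}[Intrinsic volumes]
Take $P=c_k$. By (\ref{eq:LK}) and theorem \ref{thm:main},
\[ |V_{2j}(M)|\le C(m)\,\kappa^{-j}\cosh^m(\sqrt\kappa D)\qquad(0\le j\le m), \]
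while the odd intrinsic volumes vanish. A lower bound for the sectional curvature implies one for $B$. So {\em the conjecture (\ref{eq:conj}) holds for all K\"ahler manifolds}.

The same bound holds for the integral of the absolute value of each Lipschitz--Killing curvature. For $k=1$ this extends the bound of \cite{Pe} for closed manifolds from sectional to bisectional curvature. For $k=m$ it bounds the total absolute Gauss--Bonnet curvature, which does not follow from a bound for the Betti numbers.
\end{ex}

\begin{ex}[Characteristic numbers]
For $k=m$, theorem \ref{thm:main} bounds all Chern numbers:
\[ \Bigl|\int_Mc_{i_1}\cdots c_{i_r}\Bigr|\le C(m)\cosh^m(\sqrt\kappa D). \]
Chern numbers are integers and determine the complex cobordism class. So {\em for fixed $m$, $\kappa$ and $D$, only finitely many complex cobordism classes occur}, and hence only finitely many oriented ones.

The K\"ahler assumption cannot be dropped here. In each real dimension $4l\ge8$, Dessai and Tuschmann \cite{DT} construct closed manifolds of non-negative sectional curvature in infinitely many oriented cobordism classes, and these can be scaled to have diameter one.

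An exponential dependence on $\sqrt\kappa D$ is also necessary. There are hyperbolic surfaces $S$ of arbitrarily large genus $h$ and diameter $O(\log h)$. The products $S^m$ satisfy $B\ge-1$ and have Euler characteristic $(2-2h)^m$.
\end{ex}

\begin{ex}[Collapsing]
Normalize $\kappa=2\pi$, and put $\sigma=\sigma(M,w)$. The proof of theorem \ref{thm:main} distinguishes two cases.
\begin{enumerate}
\item Suppose $\sigma\ge s_m$. By lemma \ref{lem:fib}, this holds whenever $M$ has no Fano fibration. A pseudoeffective class has non-negative intersection with a product of $m-1$ K\"ahler classes. So (\ref{eq:large}) and lemma \ref{lem:point} give
\[ \int_M|P(\Theta)\wedge\omega^{m-k}|\le C(m,P)\vol M, \]
without any condition on the diameter. In particular, if $M$ has no Fano fibration and has a non-zero Chern number, then its volume is at least a positive constant depending only on $m$.

\item Suppose $\sigma<s_m$. Then there is a Fano fibration $\pi:M\to Y$, and by (\ref{eq:eta}) a class $\eta$ with $\pi^*\eta=w-\sigma c_1(M)$. If $Y$ is a point, take $\eta=0$. Let $d=\dim Y$, and let $\chi(F)$ be the Euler characteristic of a fiber. The Whitney formula gives $\pi_*c(M)=\chi(F)\,c(Y)$. Expand $(w-\sigma c_1(M))^j$ and apply theorem \ref{thm:main} to the terms containing $\sigma$. This yields
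\[ \Bigl|V_{2j}(M)-\chi(F)\int_Yc_{d-j}(Y)\,\frac{\eta^j}{j!}\Bigr|\le C(m)\,\sigma\cosh^m(\sqrt{2\pi}D). \]
In view of (\ref{eq:LK}), this is a cohomological version of the behavior predicted in \cite{Al}: as the fibers shrink, the intrinsic volumes of $M$ approach those of the base, multiplied by the Euler characteristic of the fiber.
\end{enumerate}
\end{ex}

\begin{thebibliography}{99}

\bibitem{Al} S.~Alesker, {\em Some conjectures on intrinsic volumes of Riemannian manifolds and Alexandrov spaces}, Arnold Math. J. 4 (2018), 1--17.

\bibitem{Be} B.~Berndtsson, {\em Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009), 531--560.

\bibitem{BK} Z.~B{\l}ocki and S.~Ko{\l}odziej, {\em On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007), 2089--2093.

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, {\em The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

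\bibitem{Ca1} F.~Campana, {\em Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact}, Invent. Math. 63 (1981), 187--223.

\bibitem{Ca2} F.~Campana, {\em Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992), 539--545.

\bibitem{CH} J.~Cao and A.~H\"oring, {\em Rational curves on compact K\"ahler manifolds}, J. Differential Geom. 114 (2020), 1--39.

\bibitem{De1} J.-P.~Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem{De2} J.-P.~Demailly, {\em A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993), 323--374.

\bibitem{DPS} J.-P.~Demailly, T.~Peternell and M.~Schneider, {\em Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994), 295--345.

\bibitem{DT} A.~Dessai and W.~Tuschmann, {\em Nonnegative curvature and cobordism type}, Math. Z. 257 (2007), 7--12.

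\bibitem{EG} S.~Ejiri and Y.~Gongyo, {\em Nef anti-canonical divisors and rationally connected fibrations}, Compos. Math. 155 (2019), 1444--1456.

\bibitem{GHS} T.~Graber, J.~Harris and J.~Starr, {\em Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem{Gray} A.~Gray, {\em Tubes}, second edition, Progress in Mathematics 221, Birkh\"auser, 2004.

\bibitem{Gro} M.~Gromov, {\em Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981), 179--195.

\bibitem{Gu} H.~Guenancia, {\em Families of conic K\"ahler--Einstein metrics}, Math. Ann. 376 (2020), 1--37.

\bibitem{Ko} K.~Kodaira, {\em A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds}, Ann. of Math. 75 (1962), 146--162.

\bibitem{KMM} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, {\em Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992), 765--779.

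\bibitem{Liu} G.~Liu, {\em Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. 165 (2016), 2899--2919.

\bibitem{LS} G.~Liu and G.~Sz\'ekelyhidi, {\em Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. 32 (2022), 236--279.

\bibitem{MS} D.~McDuff and D.~Salamon, {\em $J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{Ou} W.~Ou, {\em A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

\bibitem{Pa} M.~P\u{a}un, {\em Relative adjoint transcendental classes and Albanese map of compact K\"ahler manifolds with nef Ricci curvature}, Adv. Stud. Pure Math. 74 (2017), 335--356.

\bibitem{Pe} A.~Petrunin, {\em An upper bound for the curvature integral}, St. Petersburg Math. J. 20 (2009), 255--265.

\bibitem{Sk} H.~Skoda, {\em Sous-ensembles analytiques d'ordre fini ou infini dans $\mathbb{C}^n$}, Bull. Soc. Math. France 100 (1972), 353--408.

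\bibitem{SW} L.~E.~Sol\'a Conde and J.~A.~Wi\'sniewski, {\em On manifolds whose tangent bundle is big and 1-ample}, Proc. London Math. Soc. 89 (2004), 273--290.

\bibitem{TW} V.~Tosatti and B.~Weinkove, {\em Plurisubharmonic functions and nef classes on complex manifolds}, Proc. Amer. Math. Soc. 140 (2012), 4003--4010.

\end{thebibliography}

\end{document}
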